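\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\mr}{\operatorname{mr}}
\newcommand{\dist}{\operatorname{dist}}

\title{Meridional rank and bridge distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the meridional rank conjecture for every link with a bridge sphere whose distance is large compared with its number of bridges. We deduce this from a theorem on closed $3$-manifolds: a Heegaard splitting whose distance is large compared with its genus realizes the rank of the fundamental group. No bound on the injectivity radius is assumed. We also classify the minimal generating sets of these closed manifold groups.
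\end{abstract}

\maketitle

\section{Introduction}

The group of a link is generated by meridians, and a picture of the link tells us how many suffice. If $L\subset S^3$ is drawn with $b$ local maxima, then the meridians at the maxima generate $\pi_L=\pi_1(S^3\setminus L)$. The least such $b$ is the bridge number $b(L)$. The least number of meridians that generate $\pi_L$ is the meridional rank $\mr(L)$. The meridional rank conjecture of Cappell and Shaneson says that the two numbers agree \cite[Problem 1.11]{Ki}.

The difficulty is to bound $\mr(L)$ from below, and the usual tool is a representation. An augmentation $\epsilon$ of the framed cord algebra determines a representation $V_\epsilon$ of $\pi_L$ in which every meridian fixes a hyperplane \cite{Co,Ga}. For a knot $K$ and $\epsilon(\mu)\neq1$, Cornwell deduced that
$$\dim V_\epsilon\leq \mr(K)\leq b(K).$$
This proves the conjecture for certain iterated torus knots \cite{CH} and for iterated untwisted Whitehead doubles of two-bridge knots \cite{GGLW}. However, the representations have to be built one family at a time, and one of dimension $b(K)$ need not exist \cite[Theorem 1.3]{GGLW}.

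We prove the conjecture under a hypothesis which prescribes no form for the link. The \textit{distance} of a bridge sphere is the distance, in the curve graph of the punctured sphere, between the curves bounding disks in the link complement above it and those bounding disks below it.

\begin{thm}\label{IntroLinks}
(Theorem \ref{Links}) For every $b\geq3$ there is a number $D$ with the following property. If a link $L\subset S^3$ has a $b$-bridge sphere of distance at least $D$, then
$$\mr(L)=b(L)=b.$$
\end{thm}

Thus counterexamples with a given bridge number, if there are any, have bounded distance. The theorem applies for instance to all highly twisted plats that are tall enough for their width \cite{JM}. The equality $b(L)=b$ was known from Tomova's work \cite{To}; the new part is the lower bound on $\mr(L)$.

We pass to the double branched cover and prove a statement about closed manifolds. The distance of a Heegaard splitting, due to Hempel \cite{He}, is defined in the same way.

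\begin{thm}\label{IntroClosed}
(Theorem \ref{Main}) For every $g\geq2$ and $k\geq g$ there is a number $D$ such that a closed orientable $3$-manifold $M$ with a genus $g$ Heegaard splitting of distance at least $D$ has the following properties.
\begin{itemize}
\item Rank.

The least number of generators of $\pi_1(M)$ is $g$.
\item Generating sets.

Every generating $g$-tuple of $\pi_1(M)$ is the image of a free basis of the fundamental group of one of the two handlebodies. In particular there are at most two Nielsen classes of such tuples.
\item Freeness.

Every subgroup generated by $k$ elements is free or has index at most $(k-1)/(g-1)$.
\end{itemize}
\end{thm}

The idea is that a small subgroup cannot cross a wide collar. We first show that the Heegaard surface has a very wide collar in the hyperbolic metric, even when Margulis tubes are given no length. We then build up a generating set one piece at a time and follow the convex hulls of the pieces. Their boundaries have bounded area, so each step advances only a bounded way along the collar. To know that these hulls exist, we first take them in a branched cover in which the group of a handlebody injects.

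\smallskip
Let us place these results among earlier ones. The meridional rank conjecture is known for Montesinos links \cite{BZ}, torus links \cite{RZ}, links of meridional rank two \cite{BZm}, knots whose exterior is a graph manifold \cite{BDJW}, and several families with large Coxeter quotients \cite{BBK}. The last method also reaches the fishnet families of Blair, Kjuchukova and Pfaff, which contain examples of arbitrarily large distance; see the survey in \cite[Section 1]{GGLW}.

Rank and Heegaard genus can differ for closed hyperbolic manifolds, by a theorem of Li \cite{Li}, so Theorem \ref{IntroClosed} needs some hypothesis. The closest earlier result is due to Namazi and Souto \cite{NS}, who proved that the two agree when the gluing map is a high power of a fixed generic pseudo-Anosov map. Biringer and Souto described manifolds of bounded rank with a lower bound on the injectivity radius \cite{BS2}. Without such a bound, they computed the rank of mapping tori with large translation distance \cite{BS1}. There the infinite cyclic cover is a model for the geometry, and a Heegaard splitting has no such cover. The geometry of splittings of large distance is studied by other methods in \cite{FSV,HJ}. Since a random splitting has large distance \cite{Ma}, Theorem \ref{IntroClosed} applies to it with probability tending to one.

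Our proof borrows several ideas. Sweepouts of bounded area are used as in \cite{BCW}. The branched covers are Canary's \cite{Ca1}. The area bound for convex hulls follows Kleiner \cite{Kl} and Agol \cite{Ag}. The induction over pieces of a generating graph is modeled on Kapovich--Weidmann \cite{KW} and Souto \cite{So}. We do not settle the conjecture for links of small distance, and our constants $D$ are not effective.

Section \ref{Sec:Collar} constructs the collar. Section \ref{Sec:Riem} collects what we need about variable negative curvature. Section \ref{Sec:Rank} proves the two theorems.

\section{Wide collars}\label{Sec:Collar}

Fix $g\geq2$. Throughout, $M=V_-\cup_SV_+$ is a closed orientable $3$-manifold with a genus $g$ Heegaard splitting of distance $d>2g$. It is hyperbolic, by \cite{He} and geometrization. By \cite{Jo}, no isotopy of $M$ exchanges $V_-$ and $V_+$.

A \textit{splitting surface} is a surface isotopic to $S$, and its \textit{sides} are the two handlebodies it bounds. It carries all of $\pi_1(M)$. Hence it lies in no ball or solid torus, even after disjoint disks are removed from it. A quantity is \textit{bounded} if it is bounded in terms of $g$ and the other parameters of the statement at hand, independently of $M$.

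\subsection{Deep curves}

A \textit{disk curve} on a splitting surface $\Sigma$ is an essential curve bounding a disk in one of the sides. The \textit{depth} of an essential simple closed curve on $\Sigma$ is its distance in the curve graph from the set of disk curves. The curve is \textit{deep} if its depth exceeds $10g$.

Two curves meeting $n$ times are at distance at most $n+1$. We also use Hartshorn's observation \cite{Ha}, which is proved by repeated boundary compression.
\begin{itemize}
\item[(H)] Let $P$ be a connected orientable incompressible surface with boundary in a handlebody. If $P$ is not boundary parallel, each curve of $\del P$ is within distance $2-\chi(P)$ of a disk curve.
\end{itemize}
If $c$ is deep, then $\Sigma\setminus c$ is incompressible in both sides. Moreover, neither side is a product $Q\times[0,1]$ with $Q\times\{0\}\subset\Sigma\setminus c$, since a vertical disk would meet $\del Q\times\{0\}$ only twice.

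\begin{lem}\label{Deep}
Let $\Sigma,\Sigma'$ be splitting surfaces, and let $c$ be a curve which lies on both and is deep on both.
\begin{enumerate}
\item An isotopy preserving $c$ takes $\Sigma'$ to $\Sigma$. In particular $c$ has the same depth on both surfaces.
\item Let $V_0$ be a side of $\Sigma$ with a collar removed. If $\Sigma'$ misses $V_0$, then the isotopy can be chosen to fix $V_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X$ be the exterior of $c$, and put $F=\Sigma\cap X$ and $F'=\Sigma'\cap X$. Cutting $X$ along $F$ gives back the sides of $\Sigma$. The boundary of each consists of $F$ and an annulus $A\subset\del X$ with core parallel to $c$. Since $c$ is deep, $F$ and $F'$ are incompressible and $X$ is irreducible. Having no annulus components, $F$ and $F'$ are also boundary incompressible.

Isotope $F'$, fixing $V_0$ in case (2), to minimize first $|\del F\cap\del F'|$ and then $|F\cap F'|$. The isotopies used below cross balls, solid tori, or products over subsurfaces $Q$ of $F$. None of these contains $V_0$. Indeed, the first two do not carry $\pi_1(M)$, and in the third case $Q$ would carry the group of a side, making that side a product. In particular, all arcs and circles of $F\cap F'$ are essential in both surfaces.

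Let $P$ be a component of $F'$ cut along $F$. It is incompressible in its handlebody. If $n(P)$ is the number of arcs of $\del P$ that cross $A$, then
$$2-2g=\chi(F')=\sum_P\big(\chi(P)-n(P)/2\big),$$
and no term is positive. Hence $\chi(P)\geq2-2g$ and $n(P)\leq4g-2$. By (H), $P$ is parallel to a subsurface $Q_P$ of $F\cup A$.

If $n(P)>0$, then $Q_P\cap A$ contains a rectangle. An arc across it, parallel to $c$ and with ends on $\del F'$, is homotopic rel endpoints into $F'$. It is not homotopic in $\del X$ into $\del F'$, because the boundaries meet minimally. This contradicts boundary incompressibility. So $\del F\cap\del F'=\emptyset$.

Suppose $F\cap F'\neq\emptyset$. Among the $P$ that meet $F$, choose one with $Q_P$ minimal under inclusion. If $Q_P$ does not contain $A$, then pushing across the product reduces $|F\cap F'|$. If it does, there is a vertical annulus $B$ from the core of $A$ to a curve $c'\subset P$, with interior disjoint from $F\cup F'$. Applying (H) in a side of $\Sigma'$, we see that $B$ is parallel to a collar of a curve of $\del F'$ in $F'$. This collar meets $F$, since $P$ misses $\del X$. Moving it onto $B$ again reduces $|F\cap F'|$.

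Thus $F'$ misses $F$, and each component of $F'$ is parallel to one of $F$. No two are parallel to the same one, or a side of $\Sigma'$ would be a product. Since $\chi(F')=\chi(F)$, the two surfaces are isotopic. The isotopy extends over the neighborhood of $c$.
\end{proof}

We call two disjoint closed surfaces \textit{parallel} if they cobound a product. Part (2) has the following consequence.
\begin{itemize}
\item[(A)] Two disjoint splitting surfaces are parallel if the region between them contains an annulus joining a deep curve on one to a deep curve on the other.
\end{itemize}
To see this, push a parallel copy of the first surface along the annulus until it contains the second curve.

\subsection{Cells}

Fix $\varepsilon<1$ such that $2\varepsilon$ is a Margulis constant. Consider the points of $M$ lying on an essential loop of length at most $\varepsilon$. A \textit{tube} is a component of this set which contains an essential loop of length less than $\varepsilon/2$. Tubes are solid tori about closed geodesics, and their radii and mutual distances have universal positive lower bounds.

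For $\gamma\neq1$ in $\pi_1(M)$, let $T(\gamma)\subset\bbH^3$ be the lifted tube about the axis of $\gamma$ if there is one, and the axis itself otherwise. Since $\gamma$ moves the boundary points of $T(\gamma)$ by at least $\varepsilon/2$,
\begin{equation}\label{Displace}
\sinh\big(\dist(x,\gamma x)/2\big)\geq\sinh(\varepsilon/4)\cosh\dist(x,T(\gamma))\qquad\text{for }x\notin T(\gamma).
\end{equation}

Triangulate the complement of the tubes by uniformly bi-Lipschitz simplices (see \cite{Br}), so that a collar of each tube is a triangulated product. A \textit{cell} is a tetrahedron or a tube. A \textit{region of size $R$} is a regular neighborhood of a union of at most $R$ cells, to which we add every ball bounded by a sphere in it. Regions are irreducible.

\begin{defn}
An \textit{$R$-surface} is a splitting surface $\Sigma$, transverse to the triangulation, which meets the edges in at most $R$ points, the faces in arcs, the tetrahedra in disks, and the tubes in disks and incompressible annuli. Its \textit{graph} is its intersection with the $2$-skeleton. A \textit{cycle} is a simple closed curve in the graph, and the \textit{depth} of $\Sigma$ is the least depth of an essential cycle.
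\end{defn}

Every component of the graph contains an essential cycle. Otherwise all adjacent pieces of $\Sigma$ would be disks, and $\Sigma$ would be a sphere. Any two cycles have bounded intersection number, so all essential cycles have the same depth up to a bounded error.

If $\Sigma$ meets a tube in a boundary parallel disk, the parallel disk on the torus meets boundedly many faces. The \textit{support} of $\Sigma$ is the set of cells that it meets after all such disks are pushed slightly out of the tubes. It has bounded cardinality.

\begin{lem}\label{Knots}
For each $R$ and each cell $\Delta$, there is a set of boundedly many isotopy classes of knots such that every $R$-surface with $\Delta$ in its support has an essential cycle in one of these classes.
\end{lem}

\begin{proof}
If $\Delta$ is a tetrahedron, a component of the graph lies within bounded combinatorial distance of $\Delta$. It has an essential cycle made of boundedly many arcs in faces, and there are boundedly many such curves up to isotopy.

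Let $\Delta$ be a tube. If the surface meets it in an annulus, use a boundary curve of the annulus. Its slope has bounded length on the flat torus $\del\Delta$, whose injectivity radius is bounded below, and there are boundedly many such slopes. If the surface meets $\Delta$ in a meridian disk, then $\Delta$ has bounded radius. So $\del\Delta$ has boundedly many faces, and the first case applies.
\end{proof}

\begin{lem}\label{Local}
For each $R$ there is $h=h(g,R)$ such that an $R$-surface of depth at least $h$ is incompressible in every region of size $R$ containing it.
\end{lem}

\begin{proof}
Suppose there are counterexamples $\Sigma_n\subset U_n\subset M_n$ whose depths tend to infinity. The added balls do not affect compressibility, so we ignore them. From each tube of $U_n$ which does not meet $\Sigma_n$ in meridian disks, drill out a core curve missing $\Sigma_n$. The result, together with $\Sigma_n$ and an essential cycle, has finitely many possible homeomorphism types.

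After passing to a subsequence and to one side of $\Sigma_n$, we obtain the following data. There is a fixed compact manifold $X$, with boundary components $\Sigma,T_1,\dots,T_p$ and possibly others, and a fixed curve $\beta\subset\Sigma$. It embeds in each $M_n$ so that $\Sigma$ is a splitting surface and the depth of $\beta$ tends to infinity. Each $T_j$ bounds a solid torus outside $X$ whose core is nontrivial in $\pi_1(M_n)$. Finally, $\Sigma$ compresses in the union $X_n$ of $X$ and these solid tori. Choose such data with $p$ minimal, passing to subsequences freely.

Since the depth of $\beta$ is unbounded, $\Sigma$ is incompressible in $X$. Cutting along disks and spheres, we may assume that $X$ is irreducible with incompressible boundary. A torus in $X$ separating $T_j$ from $\Sigma$ bounds a solid torus in $M_n$ containing $T_j$, and can replace $T_j$. By Kneser--Haken finiteness we may therefore assume that all such tori are parallel to $T_j$. By minimality of $p$, we may assume that the filling slopes on each $T_j$ are distinct for distinct $n$.

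We claim that no essential annulus $B\subset X$ has an end on $T_j$. If the other end were on a torus, then the boundary of a neighborhood of $B$ and the tori it meets would contain a torus separating $T_j$ from $\Sigma$ and not parallel to $T_j$. So the other end is on a component of higher genus. A neighborhood of $B$ and the $j$-th filling is then a solid torus, cut off from $X_n$ by an annulus $A$ which is incompressible for large $n$. Apply innermost disk and outermost arc arguments to $A$ and a compressing disk for $\Sigma$. Either some compressing disk misses this solid torus, or $B$ ends on $\Sigma$ in a curve disjoint from a disk curve. The first contradicts the minimality of $p$, and the second bounds the depth of $\beta$. This proves the claim.

Double $X$ along its boundary components of genus at least two. By the claim, the copies of each $T_j$ lie in hyperbolic pieces of the torus decomposition of the double. By Thurston's Dehn filling theorem, the double of $X_n$ is irreducible for large $n$. But a compressing disk for $\Sigma$ doubles to an essential sphere.
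\end{proof}

\subsection{Sweepouts}

\begin{lem}\label{Chain}
There is $R=R(g)$ with the following property. Given $h$ and $\nu$, if $d$ is large enough, then there is a finite sequence of $R$-surfaces such that
\begin{itemize}
\item all have depth at least $h$, and at least $\nu$ different depths occur;
\item consecutive ones are homotopic in a region of size $R$.
\end{itemize}
\end{lem}

\begin{proof}
In this proof, bounds depend only on $g$.

(1) \textit{Bounded area.} Consider the sweepouts of $M$ obtained from the Heegaard sweepout by families of ambient isotopies. By the Simon--Smith theorem \cite{CD}, the infimum of their maximal areas equals $\sum n_i\operatorname{area}(F_i)$ for some closed minimal surfaces $F_i$ and multiplicities $n_i$. By Ketover \cite{Ke}, $\sum n_ie_i\leq g$, where $e_i$ is the genus if $F_i$ is orientable, and $(c_i-1)/2$ if $F_i$ has $c_i$ cross-caps. By Gauss--Bonnet, $\operatorname{area}(F_i)<4\pi e_i$. Hence there is a sweepout by splitting surfaces $S_t$, $0<t<1$, of area at most $4\pi g$. They need not be disjoint.

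Take a shortest geodesic for the hyperbolic metric conformal to the induced metric on $S_t$, and let $\ell(t)$ be its depth. The geodesic has a collar whose modulus is bounded below. So it is isotopic to a simple curve $\alpha_t$ of bounded length in $M$. For nearby times these curves are at bounded distance in the curve graph. Near the two ends of the sweepout they are at bounded distance from disk curves of $V_-$ and of $V_+$ respectively. Thus $\ell$ starts at a bounded value, has bounded jumps, and reaches $d/2$ up to a bounded error. Choose a compact interval $J$ on which $\ell$ stays well above $h$ and varies by a large amount.

(2) \textit{Tightening.} Fix a small universal $\eta>0$. For each $t\in J$ there is a diffeomorphism $\phi_t$, isotopic to the identity along paths shorter than $\eta$, such that $\phi_t(S_t)$ is transverse to the triangulation and meets the edges boundedly often, and $\phi_t(\alpha_t)$ meets the faces boundedly often. To find it, cover the triangulated part by boundedly many families of disjoint small charts, and compose random cut-off translations in them. The expected intersection numbers are bounded multiples of the area and of the length.

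Let $G$ be the intersection of $\phi_t(S_t)$ with the $2$-skeleton. It contains an essential cycle, since no cell carries $\pi_1(M)$. Every essential cycle of $G$ meets $\phi_t(\alpha_t)$ boundedly often, so its depth is $\ell(t)$ up to a bounded error.

An innermost circle in a face is therefore not a disk curve. It bounds a disk in the surface, which we replace by the disk in the face, pushed off slightly. Likewise, the boundary of a compressing disk for a piece of the surface in a cell misses an essential cycle. So it also bounds a disk in the surface, which we replace. Each move is an isotopy and deletes components of the graph. The new disks lie inside cells, and the boundaries of later disks can be chosen to miss them. We end with an $R$-surface, with $R$ bounded, whose depth is $\ell(t)$ up to a bounded error. It agrees with $\phi_t(S_t)$ outside a union of disjoint disks. Call it a tightening of $\phi_t(S_t)$.

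(3) \textit{Comparison.} For $s$ near $t$, the surfaces $\phi_t(S_s)$ and $\phi_t(S_t)$ differ by an isotopy preserving the cells. Cover $J$ by finitely many such intervals. It remains to compare tightenings $\Sigma^1$ of $\Sigma=\phi(S_s)$ and $\Sigma^2$ of $\phi'(S_s)$, at a time $s$ where two intervals overlap.

The surfaces $\Sigma^1$ and $\phi\phi'^{-1}(\Sigma^2)$ share with $\Sigma$ connected subsurfaces $P_1$ and $P_2$ whose complements are unions of disks. Choose a union $U$ of boundedly many tetrahedra and tubes, with the product collars of those tubes, which contains the $3\eta$-neighborhood of every cell met by $\Sigma^1$ or $\Sigma^2$ and of every edge met by $\Sigma$. Then $\Sigma$ meets the frontier of $U$ only in circles within faces. These circles bound disks in $\Sigma$, and the disks miss $P_1\cup P_2$. Replacing the outermost ones by disks in the faces gives a map $\Sigma\to U$ which is the inclusion on $P_1\cup P_2$. Hence $\Sigma^1$ and $\Sigma^2$ induce the same homomorphism to $\pi_1(U)$, up to conjugacy. Retract the collars into the tubes away from boundedly many tetrahedra, and add balls. We obtain a region of bounded size in which $\Sigma^1$ and $\Sigma^2$ are homotopic.
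\end{proof}

\subsection{The collar}

The \textit{electric length} of a path is the length of its part outside the tubes. It defines the \textit{electric distance}.

\begin{thm}\label{Collar}
There is $\ell_0=\ell_0(g)$ with the following property. Given $m$ and $W$, if $d$ is large enough, then $M$ contains splitting surfaces $\Sigma_1,\dots,\Sigma_m$ such that
\begin{itemize}
\item they are successive levels of an embedded product $S\times[0,1]$;
\item consecutive ones are at electric distance at least $W$;
\item each $\Sigma_i$ contains a deep curve $\beta_i$ of length at most $\ell_0$.
\end{itemize}
\end{thm}

We use three standard consequences of Waldhausen's theory \cite[Section 5]{Wa}. Let $F,F',F''$ be closed connected two-sided incompressible surfaces in an irreducible $3$-manifold.
\begin{itemize}
\item[(W1)] If $F'$ and $F''$ are homotopic, they are isotopic. If they are also disjoint, they are parallel.
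\item[(W2)] If $F'$ is transverse to $F$ and can be isotoped off it, this can be done by successive pushes across products between subsurfaces of $F'$ and $F$. Each push deletes intersection curves and creates none.
\item[(W3)] If $F'$ and $F''$ are isotopic and miss $F$, and $F''$ is not parallel to $F$, then they are isotopic in the complement of $F$.
\end{itemize}

\begin{proof}
Take a sequence $F_0,\dots,F_N$ from Lemma \ref{Chain}, with $h$ large in terms of $g$. In particular, Lemma \ref{Local} applies to all regions below, since their sizes are bounded in terms of $g$. Push the boundary parallel disks out of the tubes, so that surfaces with disjoint supports are disjoint.

(1) \textit{If $F_a$ and $F_{a'}$ have disjoint supports, they are parallel.} Say $a<a'$. Let $U_j$ be the region formed by the cells met by $F_a$ or $F_j$, before or after the push. Consider the statement
\begin{itemize}
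\item[$(*)_j$] $F_j$ is isotopic in $U_j$ to a surface which misses $F_a$ and is not parallel to it in $M$.
\end{itemize}
By (W1), $(*)_a$ is false. So it suffices to show that $(*)_j$ implies $(*)_{j-1}$.

Let $F''$ be the surface given by $(*)_j$. Take a region $U$ of bounded size containing $U_j$, $U_{j-1}$ and the homotopy from $F_j$ to $F_{j-1}$. All these surfaces are incompressible in $U$, and $F_{j-1}$ is isotopic to $F''$ there. Put $F_{j-1}$ and $F_a$ in general position within their cells, so that each meets the essential cycles of the other boundedly often. Remove the inessential intersection curves by isotopies in $U_{j-1}$. The remaining curves are deep on both surfaces.

If no curves remain, then $(*)_{j-1}$ follows from (W3). Otherwise apply (W2) in $U$. After the last push we have a surface $F'$ which misses $F_a$ and is joined to it by an annulus over one of the deep intersection curves. By (A), $F'$ is parallel to $F_a$. By (W3) so is $F''$, which is a contradiction.

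(2) \textit{Many supports are disjoint.} By Lemma \ref{Deep}, the depth of a deep curve is determined by its isotopy class as a knot in $M$. By Lemma \ref{Knots}, the $F_j$ whose support contains a given cell therefore have boundedly many depths. The same then holds for those whose support shares a cell with that of a given $F_a$. Taking $\nu$ large, we can choose as many $F_j$ as we like with pairwise disjoint supports.

(3) \textit{The collar is wide.} The chosen surfaces are pairwise parallel. Since no isotopy exchanges $V_-$ and $V_+$, each has a well-defined negative side, and these sides are nested. So the surfaces are successive levels of a product. A path of electric length at most $W$ can be modified to visit each tube at most once. It then meets boundedly many cells, and each cell is met by at most one chosen surface. Hence surfaces far apart in the order are at electric distance at least $W$. Keep a sufficiently sparse subfamily. Finally, isotope each surface within its cells so that the arcs in faces have bounded length, and take an essential cycle for $\beta_i$.
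\end{proof}

\section{A Riemannian digression}\label{Sec:Riem}

The group of a handlebody does not inject into $\pi_1(M)$. We will make it inject into the group of a branched cover, at the price of variable curvature. We recall two facts about such manifolds.

\begin{itemize}
\item[(B)] Let $\gamma\subset M$ be a union of primitive closed geodesics, and $U$ a neighborhood of $\gamma$. Then $\gamma$ is homotopic in $U$ to a link $\gamma'$ such that every double cover branched along $\gamma'$ has a metric of negative curvature equal to the pulled back hyperbolic metric outside the preimage of $U$. This is due to Gromov--Thurston \cite{GT} for embedded geodesics, and to Canary \cite[Section 5]{Ca1} in general.
\item[(Q)] In a closed $3$-manifold of negative curvature, every finitely generated free subgroup of the fundamental group is quasiconvex. This follows from geometrization, tameness \cite{Ag,CG} and the covering theorem \cite{Ca2}. Such a subgroup acts cocompactly on the closed convex hull of any set on which it acts cocompactly \cite{Bo}.
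\end{itemize}

\begin{lem}\label{Hull}
Let $N$ be a complete orientable $3$-manifold of pinched negative curvature, with $\pi_1(N)$ free of rank at most $k$. Let $Y\to N$ be a $\pi_1$-surjective map of a finite connected graph with at most $n$ vertices and with geodesic edges. Let $\tilde C$ be the closed convex hull of the preimage $\tilde Y$ of $Y$ in the universal cover, and suppose that its image $C\subset N$ is compact.

Consider disjoint balls of radius $r$ in $N$ which are centered on $\del C$, miss $Y$, and are isometric to balls in $\bbH^3$. Their number is bounded in terms of $k$, $n$ and $r$ alone.
\end{lem}

\begin{proof}
Let $S_s$ be the boundary of the $s$-neighborhood of $C$. It is a closed $C^{1,1}$ surface with $\chi(S_s)=2\chi(C)\geq2-2k$. We bound its area inside the balls from above and from below, as $s\to0$.

(1) \textit{Upper bound.} We follow Kleiner \cite{Kl}. Let $\kappa$ be the determinant of the shape operator. By the Gauss equation and Gauss--Bonnet, the area inside the balls is at most $4\pi(k-1)+\int_{S_s}\kappa$. We claim that the integral has limit at most $4\pi n$.

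At almost every $p\in S_1$ the surface is twice differentiable, with a uniformly bounded shape operator $A_p$. Let $z\in C$ be the nearest point to $p$. Along the geodesic from $z$ to $p$, let $J_p$ be the Jacobi tensor with $J_p(1)=I$ and $J_p'(1)=A_p$. The shape operator of $S_s$ is $J_p'(s)J_p(s)^{-1}\geq0$, and
$$\int_{S_s}\kappa=\int_{S_1}\det J_p'(s)\longrightarrow\int_{S_1}\det J_p'(0).$$

Suppose $\det J_p'(0)\neq0$. Take a small smooth surface touching $S_1$ from outside at $p$, with shape operator $A_p-\delta I$, and move it inward by distance one. For small $\delta>0$, Riccati comparison shows that the result is smooth and strictly convex at $z$. Near $z$, the set $C$ lies on its inner side and touches it only at $z$. If $z\notin Y$, we could cut a small cap off $\tilde C$ and obtain a smaller closed convex set containing $\tilde Y$. Nor can $z$ be interior to a geodesic edge. So $z$ is a vertex of $Y$. Each vertex contributes at most the area $4\pi$ of its unit tangent sphere, which proves the claim.

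(2) \textit{Lower bound.} Lift one of the balls to a ball $B$ with center $y\in\del\tilde C$. Since $\tilde Y$ lies outside $B$, the set $\tilde C$ contains a radius of $B$. Let $z$ be its midpoint, and $\Delta$ the perpendicular disk of radius $r/4$ about $z$.

Suppose $\del\Delta$ misses $\tilde C$. Then $\Delta$ cuts the simply connected set $\tilde C$ into two parts. The connected set $\tilde Y$ lies in one of them, whose closure is locally convex and hence convex. This contradicts the minimality of $\tilde C$. So $\tilde C$ contains a point $w\in\del\Delta$, and with it the triangle $yzw$, whose shape depends only on $r$.

The set $\tilde C\cap B$ lies on one side of a plane through $y$. On the other side choose a point $o\in B$ whose distances from this plane and from the plane of the triangle are bounded below in terms of $r$. For small $s$, every segment from $o$ to the triangle crosses the lift of $S_s$, at a distance from $o$ which is bounded below. Hence the area of $S_s$ in the ball has a positive lower bound depending only on $r$.
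\end{proof}

\section{Subgroups of small rank}\label{Sec:Rank}

Take surfaces $\Sigma_1,\dots,\Sigma_m$ and curves $\beta_i$ from Theorem \ref{Collar}, with $W$ large in terms of $g$. The number $m$ will be chosen later. Write $V_1\subset\dots\subset V_m$ for their negative sides.

For $1<i<m$, the curve $\beta_i$ is nontrivial in $\pi_1(M)$. Otherwise, coning off a lift to $\bbH^3$, we would contract it in the product between $\Sigma_{i-1}$ and $\Sigma_{i+1}$. By \eqref{Displace}, it lies within bounded distance of its closed geodesic $\beta_i^*$, or of the tube about $\beta_i^*$, and nearest point projection gives a homotopy. So $\beta_i$ is homotopic to $\beta_i^*$ within that product. In particular $\beta_i^*$ is primitive.

\subsection{Confinement}

\begin{prop}\label{Confine}
For each $k$ there is $q=q(g,k)$ with the following property. Let $Y$ be a connected graph with at most $7k$ vertices and first Betti number at most $k$, mapped into $V_i$ with geodesic edges, where $i+q\leq m$. Suppose that the image $H$ of $\pi_1(Y)$ in $\pi_1(V_i)$ has infinite index.

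Then $H$ injects into $\pi_1(M)$. It acts cocompactly on the closed convex hull in $\bbH^3$ of the image of the universal cover of $Y$, and this hull projects into $V_{i+q}$. The symmetric statement holds for the positive sides.
\end{prop}

\begin{proof}
Let $q_0$ be the bound of Lemma \ref{Hull} for $n=7k$ and $r=\varepsilon/5$. Put $j=i+q_0+1$ and $q=q_0+2^{2g+1}+4$.

(1) \textit{The branched cover.} Among the $2^{2g}+1$ indices $j+2,j+4,\dots$ there are two, $a<a'$, such that $\beta_a$ and $\beta_{a'}$ agree in $H_1(S;\bbZ/2)$. Apply (B) to $\beta_a^*\cup\beta_{a'}^*$. The resulting link bounds mod $2$ in the product between $\Sigma_{a-1}$ and $\Sigma_{a'+1}$. This gives a negatively curved double branched cover $\hat M$ to which $V_{a-1}$ lifts isometrically. Fix such a lift.

The surface $\Sigma_{a+1}$ separates the two branch curves. Let $V$ be either of its sides, and $\hat V$ the preimage. We claim that $\del\hat V$ is incompressible in $\hat V$. If not, the equivariant loop theorem \cite{MY} gives an essential disk in $V$ meeting the branch curve at most once. Then $\beta_a$ or $\beta_{a'}$ is conjugate into a proper free factor of $\pi_1(V)$. A simple curve on $\del V$ with this property misses a disk curve \cite{Ly}. This is impossible for a deep curve, and the claim follows.

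Hence $\pi_1(\hat V)$ injects into $\pi_1(\hat M)$. For $V=V_{a+1}$, the composition $\pi_1(V_j)\to\pi_1(\hat V)\to\pi_1(V)$ is an isomorphism. So $\pi_1(V_j)=\pi_1(V_i)$ injects into $\pi_1(\hat M)$.

(2) \textit{The hull.} Let $N$ be the cover of $\hat M$ with group $H$. Lift $Y$ to $N$, and let $C$ be its hull as in Lemma \ref{Hull}. It is compact by (Q).

Between $\Sigma_i$ and $\Sigma_j$ there are $q_0+1$ successive products. In each choose a closed connected surface which separates the two ends, stays at distance at least one from them, and misses the tubes. This is possible because the ends are at large electric distance. Balls of radius $\varepsilon/5$ centered on these surfaces are embedded. By Lemma \ref{Hull}, one of the surfaces, say $F$, has no point of $\del C$ above it.

Let $\Omega\subset V_j$ be the side of $F$ containing $V_i$, and $\Omega'\subset N$ the component of its preimage containing $Y$. The surface $F$ projects with degree one to $S$, so it carries all of $\pi_1(V_j)$. Since $H$ has infinite index, $\del\Omega'$ is a connected infinite cover of $F$. It misses $\del C$ and cannot lie in the compact set $C$. So it misses $C$, and $C\subset\Omega'$.

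A small neighborhood of $C$ is therefore a compact hyperbolic manifold with convex boundary, and it maps into $V_j\subset M$ by a local isometry. Its universal cover embeds in $\bbH^3$ as a convex set. All the assertions follow.
\end{proof}

\subsection{Freeness}

Let $\mathbb F_k$ be the free group of rank $k$.

\begin{thm}\label{Main}
For all $g\geq2$ and $k\geq1$ there is $D$ such that the following holds when $d\geq D$. Let $\rho:\mathbb F_k\to\pi_1(M)$ be a homomorphism whose image is not free. Then the image has index at most $(k-1)/(g-1)$. If $k=g$, then $\rho$ is the composition of an isomorphism onto $\pi_1(V_-)$ or $\pi_1(V_+)$ with the map induced by inclusion.
\end{thm}

Since $\pi_1(M)$ is not free, this contains Theorem \ref{IntroClosed}.

\begin{proof}
A \textit{piece} is a compact quotient $K/H$ with its natural map to $M$, where $H\subset\pi_1(M)$ is a nontrivial free group and $K\subset\bbH^3$ is a closed convex $H$-invariant set containing $T(\gamma)$ for all $\gamma\neq1$ in $H$. Its \textit{span} is the number of surfaces $\Sigma_i$ that its image meets.

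A \textit{carrier} is a connected space $Z$, formed from disjoint pieces by attaching a finite graph, with a map to $M$ extending the maps on the pieces. We require that $\rho$ factors, up to conjugacy, as a surjection $\mathbb F_k\to\pi_1(Z)$ followed by the induced map. Let $p$ be the number of pieces, and $e$ the first Betti number of the graph obtained by collapsing each piece to a point. Then $p+e\leq k$.

Start with a rose, for which $2e+p=2k$. We describe a step which either finishes the proof or lowers $2e+p$.

(1) \textit{Clusters.} Among carriers with the same pieces and no larger $e$, choose one of least total edge length. It exists by compactness. We may assume that the edges are geodesics of positive length. Unless $Z$ is a point or a circle, in which case the image of $\rho$ is free, we may also assume that vertices outside the pieces have valence at least three. Then there are at most $3k$ edges.

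Fix a universal $r_1$ such that any broken geodesic in $\bbH^3$ with segments of length at least $r_1$ and angles at least $\pi/3$ is a quasigeodesic. Fix a universal $r\geq r_1$ with $\cosh r\geq2$, such that \eqref{Displace} gives displacement at least $r_1$ at distance $r$ from $T(\gamma)$. Define
$$\lambda_0=0,\qquad\lambda_{j+1}=6k\lambda_j+4r.$$
For some $j\leq3k$, no edge has length strictly between $\lambda_j$ and $\lambda_{j+1}$. Call an edge \textit{short} if its length is at most $\lambda_j$, and \textit{long} otherwise. A \textit{cluster} is a component of the union of the pieces, the vertices and the short edges. Put $u=3k\lambda_j$.

(2) \textit{Some cluster contains two pieces or a circuit.} Here a circuit means one that survives when the pieces are collapsed. Suppose there is no such cluster. We show that $\pi_1(Z)$ injects into $\pi_1(M)$, so that the image of $\rho$ is free, contrary to hypothesis.

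Map the universal cover of $Z$ to $\bbH^3$. To each lifted cluster assign, equivariantly, a convex set $K$: its lifted piece if it has one, and one of its points otherwise. The cluster lies within $u$ of $K$. A long edge leaving the cluster exits the $(u+r)$-neighborhood of $K$ at a point $x$, after length at least $r$. It does so after length at most $u+r$, since otherwise we could shorten $Z$ by reattaching its end to $K$.

Let $x,x'$ be the exit points of two different ends of long edges at the same lifted cluster. If the ends are in the same orbit, then $\dist(x,x')\geq r_1$ by \eqref{Displace}. If not, then $\dist(x,x')\geq r$, since otherwise we could shorten $Z$ by replacing the initial segment of the second edge by $[x,x']$.

By convexity, $[x,x']$ makes an angle of at least $\pi/2$ with the outward normal to the neighborhood at $x$. The edge arrives at $x$ from a convex set at distance $r$. So it makes an angle $\theta$ with that normal, where $\sin\theta\leq1/\cosh r\leq1/2$. Hence the angle between $[x,x']$ and the rest of the edge is at least $\pi/3$.

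A nontrivial element of $\pi_1(Z)$ which is not conjugate into a piece translates a bi-infinite reduced path of long edges and clusters. Joining successive exit points gives a quasigeodesic which it translates. So the element is nontrivial in $\pi_1(M)$. The groups of the pieces inject by definition, and the assertion follows.

(3) \textit{A new piece.} Take a cluster containing two pieces or a circuit. Its image in $\pi_1(M)$ is nontrivial, or we could delete an edge. In each of its pieces choose a base point, geodesic loops forming a free basis, and geodesic segments to all attaching points of edges. With the short edges, these form a graph $Y$ with at most $7k$ vertices and the same fundamental group as the cluster. This group is a free factor of $\pi_1(Z)$.

If all pieces have span at most $s$, then $Y$ meets at most
$$s'=ks+3k(\lambda_{3k}+1)$$
of the $\Sigma_i$. So it lies between $\Sigma_a$ and $\Sigma_{a'}$ with $a'-a\leq s'+1$, where we allow $a=0$ and $a'=m+1$. Assume $m>s'+2q+2$. Then $a'+q\leq m$ or $a-q\geq1$. In the first case we regard $Y$ as lying in the negative side of $\Sigma_{a'}$, and in the second in the positive side of $\Sigma_a$. If both inequalities hold, we do both.

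Suppose $\pi_1(Y)$ has image of finite index $i$ in the group of one of these sides. Then $1+i(g-1)\leq k$, which gives the asserted bound on the index. If $k=g$, then $i=1$ and $\pi_1(Y)$ has rank $g$. So $\pi_1(Y)=\pi_1(Z)$, and $\rho$ factors through a surjection $\mathbb F_g\to\pi_1(V_\pm)$. This is an isomorphism, and the conjugation can be absorbed into it. The proof is then finished.

Otherwise Proposition \ref{Confine} applies. The image $H\subset\pi_1(M)$ of $\pi_1(Y)$ is free and acts cocompactly on the hull of the lifted graph. The projection of this hull meets at most $s'+2q+2$ of the surfaces: in each direction, either the proposition confines it or at most $q$ surfaces remain. Add the sets $T(\gamma)$ for $\gamma\neq1$ in $H$, and take the closed convex hull $K$. Each $T(\gamma)$ is convex with its axis in the old hull, so $K$ lies within a universal distance of the union. Only finitely many orbits of tubes are added. Hence $K/H$ is a piece, and its span is at most $s'+2q+4$ because $W$ is large.

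Replace the cluster by this piece. We get a carrier with smaller $2e+p$.

(4) \textit{Choice of $m$.} The step can be repeated at most $2k$ times. The resulting bounds on the spans depend only on $g$ and $k$, and not on $m$. So we can choose $m$ in advance such that $m>s'+2q+2$ at every step, and then take $D$ from Theorem \ref{Collar}.
\end{proof}

\subsection{Meridional rank}

Let $P$ be a $b$-bridge sphere of a link $L$, with $b\geq3$. The double cover of $S^3$ branched along $L$ has a Heegaard splitting $V_-\cup_SV_+$ of genus $b-1$, where $S$ is the preimage of $P$. Let $\iota$ be the covering involution. Write $d(P)$ and $d(S)$ for the two distances; in the next lemma we make no assumption on them.

\begin{lem}\label{Lift}
There is $C=C(b)$ with $d(P)\leq C\,d(S)+C$.
\end{lem}

\begin{proof}
We use the following results. The curve graph is Gromov hyperbolic \cite{MM1}, and the disk curves of a handlebody form a uniformly quasiconvex subset \cite{MM2}. Lifting curves from $P$ to $S$ is a quasi-isometric embedding \cite{RS}. If two curves are in minimal position, then a simple closed curve made of one arc of each lies within a universal distance of any geodesic between them \cite{PS}.

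Call a curve on $S$ \textit{symmetric} if it has zero intersection number with its image under $\iota$. Let $V$ be one of the handlebodies and $c$ a symmetric curve. We claim that $V$ has a symmetric disk curve $x$ within bounded distance of every geodesic from $c$ to a disk curve of $V$.

Realize curves as geodesics in an $\iota$-invariant hyperbolic metric. For a curve or arc $x$, let $\|x\|$ be the pair consisting of its number of crossings with $c\cup\iota c$ and its length, ordered lexicographically. When counting, perturb $c\cup\iota c$ to avoid triple points. Choose a disk curve $x$ of $V$ minimizing $\|x\|$.

Let $y$ be a disk curve of $V$ crossing $x$, and let $\omega\subset y$ be the boundary arc of an outermost subdisk. Surgery along this subdisk gives two disk curves $x',x''$. After straightening them,
$$2\|x\|\leq\|x'\|+\|x''\|<\|x\|+2\|\omega\|.$$
So $2\|\omega\|>\|x\|$. There are two disjoint such arcs in $y$, and hence $\|y\|>\|x\|$. Therefore $\iota x$ does not cross $x$, and $x$ is symmetric.

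For the same $y$ and $\omega$, some component $c_1$ of $c\cup\iota c$ crosses $\omega$ at least half as often as it crosses $x$. If it crosses $\omega$ at most once, then $x$ is at bounded distance from $c$. Otherwise some arc of $c_1$ between consecutive crossings with $\omega$ meets $x$ at most twice. Closing it up along $\omega$ gives a curve made of one arc of $c_1$ and one of $y$, which meets $x$ at most twice. So $x$ is near any geodesic from $c$ to $y$. This is also clear when $y$ does not cross $x$, and the claim follows.

Let $y_\pm$ be disk curves of $V_\pm$ realizing $d(S)$, and let $c$ be any symmetric disk curve of $V_-$. The claim gives a symmetric disk curve $x_+$ of $V_+$ near a geodesic from $c$ to $y_+$. By hyperbolicity and quasiconvexity, $x_+$ is within $d(S)+O(1)$ of a disk curve of $V_-$. Applying the claim to $x_+$ and $V_-$, we find a symmetric disk curve $x_-$ of $V_-$ within $d(S)+O(1)$ of $x_+$.

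Each $x_\pm$ is isotopic to a lift of an essential curve on the punctured sphere $P$. By the equivariant Dehn lemma \cite{MY}, this curve bounds a disk meeting the corresponding trivial tangle at most once. A disk meeting it once cuts it into two trivial tangles, and so misses a compressing disk. The lemma now follows from \cite{RS}.
\end{proof}

\begin{thm}\label{Links}
For each $b\geq3$, if $L$ has a $b$-bridge sphere of sufficiently large distance, then $\mr(L)=b(L)=b$.
\end{thm}

\begin{proof}
Suppose that meridians $m_1,\dots,m_n$ generate $\pi_L$. Their images generate the quotient of $\pi_L$ by the squares of all meridians. The words of even length form a subgroup of index two in this quotient, which is the fundamental group of the double branched cover $M$. It is generated by the $n-1$ elements $m_1m_2,\dots,m_1m_n$.

By Lemma \ref{Lift}, the genus $b-1$ splitting of $M$ has large distance. By Theorem \ref{Main}, $\pi_1(M)$ has rank $b-1$. Hence $n\geq b$, and
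$$b\leq\mr(L)\leq b(L)\leq b.\qedhere$$
\end{proof}

\begin{thebibliography}{GGLW}

\bibitem[Ag]{Ag} I. Agol, \textit{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem[BBK]{BBK} S. Baader, R. Blair, A. Kjuchukova, \textit{Coxeter groups and meridional rank of links}, Math. Ann. 379 (2021).

\bibitem[BCW]{BCW} D. Bachman, D. Cooper, M. White, \textit{Large embedded balls and Heegaard genus in negative curvature}, Algebr. Geom. Topol. 4 (2004).

\bibitem[BS1]{BS1} I. Biringer, J. Souto, \textit{Ranks of mapping tori via the curve complex}, J. Reine Angew. Math. 748 (2019).

\bibitem[BS2]{BS2} I. Biringer, J. Souto, \textit{Thick hyperbolic 3-manifolds with bounded rank}, arXiv:1708.01774.

\bibitem[BDJW]{BDJW} M. Boileau, E. Dutra, Y. Jang, R. Weidmann, \textit{Meridional rank of knots whose exterior is a graph manifold}, Topology Appl. 228 (2017).

\bibitem[BZ]{BZ} M. Boileau, H. Zieschang, \textit{Nombre de ponts et g\'en\'erateurs m\'eridiens des entrelacs de Montesinos}, Comment. Math. Helv. 60 (1985).

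\bibitem[BZm]{BZm} M. Boileau, B. Zimmermann, \textit{The $\pi$-orbifold group of a link}, Math. Z. 200 (1989).

\bibitem[Bo]{Bo} B. Bowditch, \textit{Some results on the geometry of convex hulls in manifolds of pinched negative curvature}, Comment. Math. Helv. 69 (1994).

\bibitem[Br]{Br} W. Breslin, \textit{Thick triangulations of hyperbolic $n$-manifolds}, Pacific J. Math. 241 (2009).

\bibitem[CG]{CG} D. Calegari, D. Gabai, \textit{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Ca1]{Ca1} R. Canary, \textit{Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 6 (1993).

\bibitem[Ca2]{Ca2} R. Canary, \textit{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).

\bibitem[CD]{CD} T. Colding, C. De Lellis, \textit{The min-max construction of minimal surfaces}, Surv. Differ. Geom. 8 (2003).

\bibitem[Co]{Co} C. Cornwell, \textit{KCH representations, augmentations, and $A$-polynomials}, J. Symplectic Geom. 15 (2017).

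\bibitem[CH]{CH} C. Cornwell, D. Hemminger, \textit{Augmentation rank of satellites with braid pattern}, Comm. Anal. Geom. 24 (2016).

\bibitem[FSV]{FSV} P. Feller, A. Sisto, G. Viaggi, \textit{Uniform models and short curves for random 3-manifolds}, arXiv:1910.09486.

\bibitem[Ga]{Ga} H. Gao, \textit{Augmentations and link group representations}, arXiv:1903.01012.

\bibitem[GGLW]{GGLW} H. Gao, S. Gu, Z. Li, J. Wang, \textit{Meridional ranks of iterated Whitehead doubles}, arXiv:2611.15673.

\bibitem[GT]{GT} M. Gromov, W. Thurston, \textit{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[HJ]{HJ} U. Hamenst\"adt, F. J\"ackel, \textit{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, arXiv:2206.10438.

\bibitem[Ha]{Ha} K. Hartshorn, \textit{Heegaard splittings of Haken manifolds have bounded distance}, Pacific J. Math. 204 (2002).

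\bibitem[He]{He} J. Hempel, \textit{3-manifolds as viewed from the curve complex}, Topology 40 (2001).

\bibitem[Jo]{Jo} J. Johnson, \textit{Bounding the stable genera of Heegaard splittings from below}, J. Topol. 3 (2010).

\bibitem[JM]{JM} J. Johnson, Y. Moriah, \textit{Bridge distance and plat projections}, Algebr. Geom. Topol. 16 (2016).

\bibitem[KW]{KW} I. Kapovich, R. Weidmann, \textit{Freely indecomposable groups acting on hyperbolic spaces}, Internat. J. Algebra Comput. 14 (2004).

\bibitem[Ke]{Ke} D. Ketover, \textit{Genus bounds for min-max minimal surfaces}, J. Differential Geom. 112 (2019).

\bibitem[Ki]{Ki} R. Kirby (ed.), \textit{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem[Kl]{Kl} B. Kleiner, \textit{An isoperimetric comparison theorem}, Invent. Math. 108 (1992).

\bibitem[Li]{Li} T. Li, \textit{Rank and genus of 3-manifolds}, J. Amer. Math. Soc. 26 (2013).

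\bibitem[Ly]{Ly} H. Lyon, \textit{Incompressible surfaces in the boundary of a handlebody---an algorithm}, Canad. J. Math. 32 (1980).

\bibitem[Ma]{Ma} J. Maher, \textit{Random Heegaard splittings}, J. Topol. 3 (2010).

\bibitem[MM1]{MM1} H. Masur, Y. Minsky, \textit{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM2]{MM2} H. Masur, Y. Minsky, \textit{Quasiconvexity in the curve complex}, Contemp. Math. 355 (2004).

\bibitem[MY]{MY} W. Meeks, S.-T. Yau, \textit{The equivariant Dehn's lemma and loop theorem}, Comment. Math. Helv. 56 (1981).

\bibitem[NS]{NS} H. Namazi, J. Souto, \textit{Heegaard splittings and pseudo-Anosov maps}, Geom. Funct. Anal. 19 (2009).

\bibitem[PS]{PS} P. Przytycki, A. Sisto, \textit{A note on acylindrical hyperbolicity of mapping class groups}, Adv. Stud. Pure Math. 73 (2017).

\bibitem[RS]{RS} K. Rafi, S. Schleimer, \textit{Covers and the curve complex}, Geom. Topol. 13 (2009).

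\bibitem[RZ]{RZ} M. Rost, H. Zieschang, \textit{Meridional generators and plat presentations of torus links}, J. London Math. Soc. 35 (1987).

\bibitem[So]{So} J. Souto, \textit{The rank of the fundamental group of certain hyperbolic 3-manifolds fibering over the circle}, Geom. Topol. Monogr. 14 (2008).

\bibitem[To]{To} M. Tomova, \textit{Multiple bridge surfaces restrict knot distance}, Algebr. Geom. Topol. 7 (2007).

\bibitem[Wa]{Wa} F. Waldhausen, \textit{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).

\end{thebibliography}

\end{document}
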